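# Lehmer's problem on C.M. abelian varieties with a linear exponent of the logarithm

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $A$ be a C.M. abelian variety of dimension $g$ over a number field. David–Hindry, Ratazzi and Carrizosa proved lower bounds for the Néron–Tate height on $A$ that are optimal up to a power of a logarithm, with an exponent growing superexponentially in $g$. We prove Ratazzi's theorem with exponent $2g+1/g$, and Carrizosa's fully relative theorem with exponent $g^2+2g+1/g$. The zero estimate and the descent are replaced by an interpolation theorem for points of small height, which rests on the arithmetic Hodge index theorem.

*Classification:* 11G50, 11G10, 14G40, 14K22

*Keywords:* abelian varieties, complex multiplication, normalised height, Lehmer's problem

## 1. Introduction

### 1.1 Introduction

This article concerns the smallest possible height of a point of an abelian variety that lies in no proper torsion subvariety. In the C.M. case, Laurent [Lau] in dimension one, and then David and Hindry [DH] in general, obtained the conjectured bound up to a power of a logarithm. Ratazzi [Ra] extended this to the division fields of the variety, and Carrizosa [Ca] to the whole torsion field. In dimension $g$ these proofs extrapolate repeatedly and end with a descent, which makes the exponent of the logarithm superexponential in $g$.

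For tori over $\mathbb Q$, Amoroso and Viada [AV2] obtained a polynomial exponent. It is remarked in [CVV] that their induction can replace Carrizosa's descent. Here we obtain a linear exponent in Ratazzi's setting and a quadratic one in Carrizosa's.

The proof has two parts. We first show, without Frobenius morphisms, that small points impose independent conditions in low degree unless they concentrate on translates of abelian subvarieties. After that, the Frobenius congruences are needed only once, in a single determinant.

Several ideas are borrowed.

- Covering small points by translates, using degrees of incomplete definition, comes from Amoroso and Viada [AV1].
- Comparing canonical measures on a power of a subvariety comes from Ullmo and Zhang [U, Z2]. The Hodge index theorem is used on powers of curves by Wilms [Wi].
- The congruences descend from Dobrowolski [Do], through [AD, DH]. The determinant follows Cantor and Straus [CS].
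- The distinction between small and large ramification, and the normalisation by a torsion point, come from [ADv, AZ, De, Ca].

### 1.2 Statements

Let $A/K$ be an abelian variety of dimension $g$ over a number field, $L$ a symmetric ample line bundle, and $\hat h$ its Néron–Tate height. Put $K_n=K(A[n])$ and $K_{\rm tors}=\bigcup K_n$.

**Definition 1.1.** For an algebraic extension $F/K$, the *obstruction index* $\delta_F(P)$ of $P\in A(\overline K)$ is the minimum of $(\deg_LV)^{1/\operatorname{codim}V}$ over the $F$-irreducible subvarieties $V\subsetneq A$ containing $P$.

A *torsion coset* is the translate of an abelian subvariety by a torsion point.

**Conjecture (relative abelian Lehmer problem).** *If $P$ lies in no proper torsion coset, then $\hat h(P)\ge c(A/K,L)/\delta_{K_{\rm tors}}(P)$.*

**Theorem A (Ratazzi [Ra]).** *Suppose that $A$ has C.M. Put $\delta=\delta_{K_n}(P)$, $\delta^\star=[K_n:K]\delta$ and $\kappa=(g+1)!\,(2g+5)(g+2)(2g\cdot g!)^g$. For some $c=c(A/K,L)>0$, either*
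$$\hat h(P)\ge \frac c\delta\Big(\frac{\log\log3\delta^\star}{\log2\delta^\star}\Big)^{\kappa},$$
*or $P$ lies in a proper torsion subvariety $V$ over $K_n$ with $(\deg V)^{1/\operatorname{codim}V}\le c^{-1}\delta(\log2\delta^\star)^{2g+2\kappa}$.*

Carrizosa [Ca] removed the factor $[K_n:K]$, again with a superexponential exponent. Our results are as follows. In each of them $A$ has C.M. and $C$ depends only on $A/K$ and $L$.

**Theorem 1.1.** *Let $F$ be one of the fields $K_n$, or an abelian extension of $K$. Suppose that $F/K$ is ramified above at most $\nu$ prime numbers. For $P\in A(\overline K)$ put $\delta=\delta_F(P)$ and*
$$\Theta=C\,\delta\,(\log3\delta+\nu)^{2g+1/g}.$$
*Then either $\hat h(P)\ge1/\Theta$, or $P$ lies in a proper torsion coset whose $F$-conjugates have a union $V$ with $(\deg V)^{1/\operatorname{codim}V}\le\Theta$.*

For $F=K_n$ one can take $\nu\ll\log(2[K_n:K])$, by [Ra, §2.1]. So Theorem 1.1 contains Theorem A. For abelian surfaces the exponent falls from $13824$ to $9/2$.

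**Theorem 1.2.** *Let $F=K_{\rm tors}$ or $F=K^{\rm ab}$. For $P\in A(\overline K)$ put $\delta=\delta_F(P)$ and*
$$\Theta=C\,\delta\,(\log3\delta)^{g^2+2g+1/g}.$$
*Then either $\hat h(P)\ge1/\Theta$, or $P$ lies in a proper torsion coset $V$ with $(\deg V)^{1/\operatorname{codim}V}\le\Theta$.*

In terms of the degree of $P$ the exponents are smaller.

**Theorem 1.3.** *Suppose that $P$ lies in no proper torsion coset. With $D=[K(P):K]$ and $D'=[K_{\rm tors}(P):K_{\rm tors}]$,*
$$\hat h(P)\ge\frac{1}{CD^{1/g}(\log3D)^{(3g+1)/2+1/g}},\qquad \hat h(P)\ge\frac{1}{CD'^{1/g}(\log3D')^{g^2+(3g+1)/2+1/g}}.$$

**Remark.** For $g=1$ the exponents are $3$ and $4$. Apart from factors $\log\log$, these are the exponents of [Do, Lau] and of the relative bound for $\mathbb G_m$ in [ADe]. We do not prove the conjecture itself, which contains the elliptic Lehmer problem. Nor do we reach a linear exponent in Theorem 1.2. The quadratic term comes from the third case in §5.3.

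**Plan of the article.** Section 2 collects preliminaries. Section 3 proves the interpolation theorem for small points. Section 4 contains the congruences and the determinant. Section 5 proves the three theorems.

## 2. Arithmetico-geometric preliminaries

In Sections 2–4 we assume that $A$ has good reduction everywhere, with Néron model $\mathcal A$. We also assume that $\operatorname{Lie}\mathcal A$ has a fixed basis over $\mathcal O_K$, and that $L$ gives a projectively normal embedding. All constants, including those implied by $\ll$ and $O(\cdot)$, depend only on these data.

Subvarieties are irreducible and defined over $\overline K$. A *translate* is a translate of an abelian subvariety, possibly a point or $A$. A *section of degree $n$* is an element of $H^0(A,L^{\otimes n})$.

### 2.1 Interpolation

Let $X$ have dimension $d$ and codimension $r$. Let $I_X(n)$ be the space of sections of degree $n$ vanishing on $X$. Write $H_X(n)$ for its codimension and $Z_X(n)$ for its common zero set. Let $\omega(X)$ be the least $n\ge1$ such that $X$ is a component of $Z_X(n)$.

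The theorems of Chardin [Ch] and Chardin–Philippon [CP, Cor. 3] give an integer $C_0\geq 2$ such that
$$H_X(n)\ll n^d\deg X\quad(n\ge1),\qquad H_X(n)\gg n^d\deg X\quad(n\ge C_0\,\omega(X)).\tag{2.1}$$

The first part of the next lemma is close to results of [CP] and [Wa].

**Lemma 2.1.** *Let $X\ne A$ and $\omega=\omega(X)$.*

1. *There is $X'\supset X$ of dimension $d+1$ with $\omega\ll\deg X/\deg X'$.*
2. *For some $n_0\ll\omega$ there are $f_1,\dots,f_r\in I_X(n_0)$ whose differentials are independent at the generic point of $X$.*

*Proof.* (1) Put $m_0=1$. For $1\le i\le r$, let $m_i$ be the least $m\geq1$ such that every component of $Z_X(m)$ containing $X$ has codimension at least $i$. Thus $m_r=\omega$.

We first find $W\supset X$, of codimension $j<r$, with $\omega^{r-j}\deg W\ll\deg X$. If $m_{j+1}\le C_0m_j$ for all $j$, then $\omega\ll1$ and we take $W=A$. Otherwise take the largest $j$ with $m_{j+1}>C_0m_j$, and put $m=m_{j+1}-1\gg\omega$. Then $Z_X(m)$ has a component $W\supset X$ of codimension $j$. It is also a component of $Z_X(m_j)$, so $\omega(W)\le m_j$. Since $H_W(m)=H_X(m)$, the required inequality follows from (2.1).

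Now cut $W$ properly $r-j-1$ times by elements of $I_X(\omega)$, each time keeping a component that contains $X$. This gives $X'$ with $\deg X'\le\omega^{r-j-1}\deg W$.

(2) Let $\mathfrak b$ be the ideal sheaf generated by $I_X(\omega)$, and let $c\le r$ be its log canonical threshold at the generic point of $X$. At that point the multiplier ideal $\mathcal J(\mathfrak b^c)$ is the ideal of $X$. By Nadel vanishing and Castelnuovo–Mumford regularity [Laz, §9.4], $\mathcal J(\mathfrak b^c)\otimes L^{\otimes n_0}$ is globally generated for $n_0=r\omega+g+1$. ∎

For a finite set $\Sigma$, let $E_\Sigma$ be the exceptional divisor of the blow-up of $A$ along $\Sigma$.

**Lemma 2.2.** *Let $\tau\ge1$, and suppose that $|\Sigma\cap X|\le\tau^{\dim X}\deg X$ for every subvariety $X$. Then $C_1\tau L-E_\Sigma$ is ample, for a constant $C_1$.*

*Proof.* Let $Q\ge C_0$ be a large constant integer and put $m_i=Q^i\lceil\tau\rceil$ for $0\le i\le g$. Let $Y$ be a curve. The largest dimension of a component of $Z_Y(m_i)$ containing $Y$ lies in $[1,g]$ and does not increase with $i$. So for some $i$, the sets $Z_Y(m_i)$ and $Z_Y(m_{i+1})$ have a common component $X\supset Y$.

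Then $\omega(X)\le m_i$, and (2.1) gives $H_Y(m_{i+1})=H_X(m_{i+1})>|\Sigma\cap Y|$. Hence some section of degree $m_{i+1}$ vanishes on $\Sigma\cap Y$ but not on $Y$. By Bézout's theorem, $\sum_{x\in\Sigma}\operatorname{mult}_xY\le m_g\deg Y$. Thus $m_gL-E_\Sigma$ is nef, and $(m_g+1)L-E_\Sigma$ is ample. ∎

### 2.2 Local expansions and small sections

Sums $\sum_v$ run over the places of a large enough number field $K'$, with weights $[K'_v:\mathbb Q_v]/[K':\mathbb Q]$. We give $L$ its canonical metrics and write $\|s\|_v$ for the supremum norm.

At $x\in A(\mathbb C_v)$ we use coordinates $z_1,\dots,z_g$ whose differentials are dual to the fixed basis.

- If $v$ is finite, they are translated coordinates of the formal group. They identify the residue class of $x$ with the open unit polydisc. We use a frame of $L$ of norm $1$.
- If $v$ is infinite, we use $z\mapsto x+\exp z$ and a frame of norm $e^{-q(z)}$, where $q$ is a fixed Hermitian form.

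Let $\partial^as(x)$ be the Taylor coefficients of a section $s$ of degree $n$. Cauchy's inequalities give
$$|\partial^as(x)|_v\le\|s\|_v\quad(v\nmid\infty),\qquad |\partial^as(x)|_v\le\|s\|_v\,e^{O(n\varrho^2)}\varrho^{-|a|}\quad(v\mid\infty,\ \varrho>0).\tag{2.2}$$

Consider a determinant $\Delta=\det(\partial^as_j(x))$, with the $s_j$ of degree $n$. Suppose that whenever $(x,a)$ is a row, so is every $(x,b)$ with $|b|<|a|$. Changes of coordinates and frames that preserve the leading terms act on the rows by unipotent matrices. So $\Delta$ is a well-defined element of $\bigotimes_{(x,a)}L_x^{\otimes n}$. If $\Delta\ne0$, the product formula reads
$$\sum_v\log|\Delta|_v=-n\sum_{(x,a)}\hat h(x).\tag{2.3}$$

Call a section *small* if $\|s\|_v\le1$ for finite $v$ and $\|s\|_v\ll1$ for infinite $v$.

**Lemma 2.3.** *If $n=m^2$, the small sections span $H^0(A,L^{\otimes n})$ over $\overline K$.*

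*Proof.* The pull-back by $[m]$ of a fixed nonzero integral section of $L$ is small. At each place, an element of the theta group of $L^{\otimes n}$ multiplies the canonical metric by a constant. The elements of finite order are therefore isometries. They generate the theta group modulo scalars, and that group acts irreducibly on the sections [Mu]. ∎

## 3. Small points on subvarieties

The essential minimum $\hat\mu(X)$ is the infimum of the $h$ such that the points of height at most $h$ are dense in $X$. Put $\hat h(X)=\overline L^{d+1}\cdot X/((d+1)\deg X)$. We use the following results.

**Theorem B (Zhang [Z1, §1]).** *We have $\hat h(X)\le\hat\mu(X)\le(d+1)\hat h(X)$. For every $\varepsilon>0$ there are $m\ge1$ and $0\ne s\in H^0(X,L^{\otimes m})$ with $\sum_v\log\sup_X\|s\|_v\le-m(\hat h(X)-\varepsilon)$.*

**Theorem C (Yuan–Zhang [YZ]).** *Let $Y$ be a normal, geometrically connected projective variety of dimension $m$ over a number field. Let $\overline L_1,\dots,\overline L_{m-1}$ be nef adelic line bundles with each $L_i$ big. If $\overline M$ is integrable and $M\cdot L_1\cdots L_{m-1}=0$, then $\overline M^2\cdot\overline L_1\cdots\overline L_{m-1}\le0$.*

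### 3.1 The essential minimum

Galateau's lower bounds for $\hat\mu(X)$ [Ga] lose a large power of a logarithm. We need a bound with no such loss, but only in terms of $\omega(X)$.

**Proposition 3.1.** *If $X$ is not a translate, then $\hat\mu(X)\gg1/\omega(X)$.*

Fix an embedding $\overline K\subset\mathbb C$. We view real Néron–Severi classes as Hermitian forms on $\operatorname{Lie}A$, and as invariant $(1,1)$-forms.

Let $M$ be a positive definite form and $W$ a subspace. Write $\Pi_W$ for the $M$-orthogonal projector onto $W$, and $M_W$ for the form $z\mapsto\min_{w\in W}M(z-w)$. Put $\Pi_x=\Pi_{T_xX}$. On subspaces of dimension $d$ we use the distance given by
$$\operatorname{dist}_M(U,W)^2=\tfrac12\|\Pi_U-\Pi_W\|^2=d-\operatorname{tr}\Pi_U\Pi_W .$$
Let $\mu_M$ be the probability measure $M^d/\deg_MX$ on $X$, and define
$$\eta_M(X,W)=\int_X\operatorname{dist}_M(T_xX,W)^2\,d\mu_M=\frac d{\deg_MX}\int_XM_W\wedge M^{d-1}.\tag{3.1}$$
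Finally put $\eta_M(X)=\min_W\eta_M(X,W)$. This measures how much the tangent spaces of $X$ vary.

**Lemma 3.2.** *If $0<d<g$, then $\eta_L(X)^4\ll\omega(X)\hat\mu(X)$.*

*Proof.* Let $\widetilde X$ be a resolution of $X$ on which the Gauss map $\gamma$ is a morphism. On $\widetilde X\times\widetilde X$, let $\overline{\mathcal N}_\pm$ be the pull-backs of $\overline L$ by $(x,y)\mapsto x\pm y$. They are nef. Put
$$\overline{\mathcal N}=\tfrac12(\overline{\mathcal N}_++\overline{\mathcal N}_-)=\overline L\boxtimes\overline L,\qquad \overline{\mathcal Q}=\tfrac12(\overline{\mathcal N}_+-\overline{\mathcal N}_-),\qquad \overline{\mathcal N}'=2\overline{\mathcal N}+\overline{\mathcal Q}.$$
Both $\overline{\mathcal N}$ and $\overline{\mathcal N}'=\overline{\mathcal N}+\overline{\mathcal N}_+$ are nef, with big underlying bundle.

At an infinite place, the curvature of $\mathcal Q$ relative to that of $\mathcal N$ has trace $0$, and its square has trace $2\operatorname{tr}\Pi_x\Pi_y$. With $b=d(2d-1)$ we get the identities of forms
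$$\mathcal Q\wedge\mathcal N^{2d-1}=0,\qquad \mathcal Q^2\wedge\mathcal N^{2d-2}=-b^{-1}\operatorname{tr}(\Pi_x\Pi_y)\,\mathcal N^{2d}.$$
In particular the mean $t\in[0,d]$ of $\operatorname{tr}\Pi_x\Pi_y$ for $\mu_L\otimes\mu_L$ is rational, and it is the same at all infinite places. Put $\phi=\operatorname{tr}\Pi_x\Pi_y-t$ and $\overline{\mathcal R}=\overline{\mathcal Q}+\frac t{2b}\overline{\mathcal N}$. Then
$$\mathcal R\wedge\mathcal N'\wedge\mathcal N^{2d-2}=-b^{-1}\phi\,\mathcal N^{2d},$$
and this form has integral zero.

View $\phi$, taken at all infinite places, as a metric on the trivial bundle. By Theorem C, the pairing
$$\langle\alpha,\alpha'\rangle=\alpha\cdot\alpha'\cdot\overline{\mathcal N}'\cdot\overline{\mathcal N}^{2d-2}/(\mathcal N^{2d})$$
is negative semidefinite on the span of $\overline{\mathcal R}$ and $\phi$. Hence
$$\langle\overline{\mathcal R},\phi\rangle^2\le\langle\overline{\mathcal R},\overline{\mathcal R}\rangle\langle\phi,\phi\rangle.\tag{3.2}$$
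We estimate the three terms.

Every monomial of degree $2d+1$ in $\overline{\mathcal N}_\pm$ lies between $0$ and $(2\overline{\mathcal N})^{2d+1}$. Theorem B applied to $X\times X$ therefore gives $|\langle\overline{\mathcal R},\overline{\mathcal R}\rangle|\ll\hat\mu(X)$.

Up to a constant, $\phi$ is the pull-back by $\gamma\times\gamma$ of a fixed smooth function on a product of Grassmannians. So $i\partial\phi\wedge\bar\partial\phi$ is bounded by a constant times the pull-back of the Fubini–Study form. Since $\mathcal N'\le3\mathcal N$ as forms, integration by parts gives
$$|\langle\phi,\phi\rangle|\ll\frac{\gamma^*\mathcal O(1)\cdot L^{d-1}}{\deg X}\le rn_0\ll\omega(X).$$
The middle inequality holds because $\gamma$ is given by $df_1\wedge\dots\wedge df_r$, with the $f_i$ of Lemma 2.1.

Finally let $\overline\Pi=\int\Pi_x\,d\mu_L$ and $\xi_x=\Pi_x-\overline\Pi$. The three terms of
$$\phi=\operatorname{tr}\xi_x\xi_y+\operatorname{tr}\xi_x\overline\Pi+\operatorname{tr}\overline\Pi\xi_y$$
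are orthogonal in $L^2$. The covariance operator of $\xi$ acts on a real space of dimension $g^2$ and has trace $d-t$. Its squared Hilbert–Schmidt norm is $\iint(\operatorname{tr}\xi_x\xi_y)^2$. So $\iint\phi^2\ge(d-t)^2/g^2$ at every infinite place, and $|\langle\overline{\mathcal R},\phi\rangle|\gg(d-t)^2$.

Since $d-t=\int\eta_L(X,T_yX)\,d\mu_L(y)\ge\eta_L(X)$, the lemma follows from (3.2). ∎

When $\eta_L(X)$ is small, we change the polarisation.

**Lemma 3.3.** *If $X$ is not a translate, there are an ample real class $M\le L$ and $\epsilon>0$ such that*
$$\eta_M(X)\gg1,\qquad\deg_MX\ll\epsilon^d\deg X,\qquad\deg_MY\gg\epsilon^d\deg Y\ \text{ for every subvariety }Y.$$

*Proof.* Put $\theta=1/100$. If $\eta_L(X)\ge\theta$, take $M=L$ and $\epsilon=1$. Otherwise put $\epsilon=\eta_L(X)$. It is positive because the Gauss map is not constant.

Let $1\ge\lambda_1\ge\dots\ge\lambda_g\ge0$ be the eigenvalues of $\overline\Pi$, whose sum is $d$. The minimum $\epsilon$ is attained at the span $V$ of the first $d$ eigenvectors, and
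$$\epsilon=\sum_{i>d}\lambda_i=\sum_{i\le d}(1-\lambda_i).$$
So $\lambda_{d+1}<\lambda_d$, and $1-\Pi_V$ is a real polynomial in $\overline\Pi$.

By hard Lefschetz, $X\cdot L^{d-1}=\beta\cdot L^{g-2}$ in cohomology for some $\beta\in{\rm NS}(A)_{\mathbb Q}$. Pairing with invariant $(1,1)$-forms shows that $\overline\Pi$ is a rational multiple of $\operatorname{tr}\beta-\beta$. Here we identify ${\rm NS}(A)_{\mathbb R}$ with the Rosati-symmetric part of ${\rm End}(A)_{\mathbb R}$, which is stable under polynomials. Hence $L_V$ is a nef real Néron–Severi class.

Put $M=\epsilon L+\theta L_V$. Relative to $L$, it has the eigenvalue $\epsilon$ with multiplicity $d$, and its other eigenvalues equal $\epsilon+\theta$. This gives $M\le L$ and the last inequality of the lemma.

By (3.1), $L_V\cdot L^{d-1}\cdot X=(\epsilon/d)\deg X$. The Khovanskii–Teissier inequalities [Laz, §1.6] then give $L_V^j\cdot L^{d-j}\cdot X\le(\epsilon/d)^j\deg X$. Expanding, and using $M_V=(\epsilon+\theta)L_V$, we find
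$$\epsilon^d\deg X\le\deg_MX\le3\epsilon^d\deg X,\qquad\eta_M(X,V)\le6\theta.$$

Let $W$ realise $\eta_M(X)$. The triangle inequality gives $\operatorname{dist}_M(V,W)\le2\sqrt{6\theta}<1/2$. So for $z\in V^\perp$,
$$M_W(z)\ge\tfrac34M(z)\ge\tfrac34\theta L_W(z).$$
As $V^\perp$ is a complement of $W$, we have $M_W\ge\frac34\theta L_W$ everywhere. Since $M\ge\epsilon L$, formula (3.1) gives
$$\eta_M(X,W)\ge\frac{\theta}{4\epsilon}\,\eta_L(X,W)\ge\frac\theta4.\qquad∎$$

*Proof of Proposition 3.1.* Let $\alpha\in{\rm End}(A)_{\mathbb R}$ represent the class $M$ of Lemma 3.3. Approximate $\alpha^{-1/2}$ by $\psi/q$, with $\psi$ an isogeny and $q$ a positive integer. After replacing $M$ by a class between $M/2$ and $2M$, we may assume $\psi^*M=q^2L$. The three inequalities of the lemma persist, and $M\le2L$.

Let $X_1$ be a component of $\psi^{-1}X$. Then
$$\eta_L(X_1)=\eta_M(X)\gg1,\qquad\hat\mu(X_1)\le2q^{-2}\hat\mu(X).$$
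Take $X_1'\supset X_1$ as in Lemma 2.1. Some element of $I_X(\omega(X))$ does not vanish on $\psi X_1'$, and its pull-back cuts $X_1'$ in a cycle containing $X_1$. Therefore
$$\omega(X_1)\ll\frac{\deg X_1}{\deg X_1'}=q^2\,\frac{\deg_{\psi^*M}X_1}{\deg_{\psi^*M}X_1'}\ll q^2\,\frac{\deg_{\psi^*L}X_1}{\deg_{\psi^*L}X_1'}\le q^2\omega(X).$$
Lemma 3.2 applied to $X_1$ gives $1\ll\omega(X)\hat\mu(X)$. ∎

### 3.2 A hypersurface through the small points

**Lemma 3.4.** *Let $0<d<g$, and let $n$ be a square exceeding a large constant times $\omega(X)$. Let $\Sigma\subset X(\overline K)$ consist of points of height at most $h$. If every section of degree $n$ that vanishes on $\Sigma$ vanishes on $X$, then*
$$\hat\mu(X)\ll h+\frac{\log n}n.$$

*Proof. Step 1: choice of points.* Take $f_1,\dots,f_r$ as in Lemma 2.1. Number the invariant derivations so that the minor $\det(\partial_jf_i)_{j>d}$ is not identically zero on $X$.

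Let $s_0$ be a section of degree $1$ that is not zero on $X$. The expressions $s_0^{n_0+1}\partial_j(f_i/s_0^{n_0})$ are sections of degree $n_0+1$. Their determinant $s_1$ has degree at most $n/2$ and is not zero on $X$. At the points of $X$ where $s_1\neq0$, the minor is nonzero and $X$ is smooth, with local coordinates $z_1,\dots,z_d$.

Put $n_1=\lfloor n/2\rfloor$. A section of degree $n_1$ vanishing on $\Sigma\cap\{s_1\ne0\}$ vanishes on $X$. So this set contains a subset $\Sigma_1$ of $H_X(n_1)$ points imposing independent conditions in degree $n_1$. Extend it to a set $\Sigma_0\subset\Sigma$ of $H_X(n)$ points imposing independent conditions in degree $n$. By (2.1), both sets have cardinality $\asymp R:=n^d\deg X$.

*Step 2: the size of the germs of $X$.* Consider the linear forms
$$s(x)\quad(x\in\Sigma_0),\qquad\partial_js(x)\quad(x\in\Sigma_1,\ j>d)$$
on sections of degree $n$. The first family has kernel $I_X(n)$. The second is independent on that kernel, as the multiples of the $f_i$ show. By Lemma 2.3, these forms have a nonzero determinant $\Delta$ on suitable small sections.

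For $x\in\Sigma_1$, let $J_v(x)$ be the supremum of $|\det(\partial_jf'_i(x))_{j>d}|_v$ over all $f'_1,\dots,f'_r\in I_X(n)\otimes\mathbb C_v$ of norm at most $1$. At each $v$, a unimodular or unitary change of columns moves the last $r|\Sigma_1|$ columns into $I_X(n)\otimes\mathbb C_v$. The matrix becomes block triangular, and its size is $O(R)\le n^{O(1)}$. Laplace expansion gives
$$|\Delta|_v\le\prod_{x\in\Sigma_1}J_v(x)\quad(v\nmid\infty),\qquad|\Delta|_v\le n^{O(R)}\prod_{x\in\Sigma_1}J_v(x)\quad(v\mid\infty).$$
Also $J_v\le1$ at finite places and $J_v\le n^{O(1)}$ at infinite ones. By (2.3), at least half of the points $x\in\Sigma_1$ satisfy
$$\sum_v\log^+\frac1{J_v(x)}\ll nh+\log n.\tag{3.3}$$

Apply the implicit function theorem (Hensel's lemma if $v$ is finite) to sections that nearly attain $J_v(x)$. It shows that the germ of $X$ at $x$ extends to a graph over $|z_1|,\dots,|z_d|<\varrho_v$, where
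$$\varrho_v=J_v(x)^2\quad(v\nmid\infty),\qquad\varrho_v=n^{-O(1)}\min(1,J_v(x))^2\quad(v\mid\infty).$$
The graph stays in $|z|<1$, respectively in $|z|\le n^{-1/2}$. It lies in $X$ by analytic continuation.

*Step 3: conclusion.* We may assume $\hat\mu(X)>0$. Theorem B gives $0\neq s\in H^0(X,L^{\otimes m})$ with
$$\sum_v\log\sup_X\|s\|_v\le-\frac{m\,\hat\mu(X)}{d+2}.$$
Let $t_x$ be its order of vanishing at $x\in\Sigma_1$.

Since $\Sigma_1$ is independent in degree $n_1$, it is cut out by sections of degree $n_1+1\le n$. Intersecting $\operatorname{div}s$ with $d-1$ general such sections gives $\sum t_x\le mn^{d-1}\deg X$. So some $x$ satisfying (3.3) has $t_x\ll m/n$.

Take a nonzero Taylor coefficient of $s$ of order $t_x$ at $x$. It is an element of $L_x^{\otimes m}$. Cauchy's inequality on the graphs and the product formula give
$$-mh\le-\frac{m\,\hat\mu(X)}{d+2}+O\Big(\frac mn\Big)+t_x\sum_v\log\frac1{\varrho_v}.$$
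By (3.3), the last term is $\ll m(h+n^{-1}\log n)$. ∎

Taking for $n$ a square comparable to a large multiple of $\omega(X)\log2\omega(X)$, and using Proposition 3.1, we obtain the following.

**Corollary 3.5.** *There is a constant $c>0$ with the following property. If $X$ is not a translate, some section of degree $\ll\omega(X)\log2\omega(X)$ is not zero on $X$ and vanishes at all points of $X$ of height at most $c/\omega(X)$.*

### 3.3 Covering by translates

Given $\tau,\Lambda\ge1$, define the *weight* of a subvariety $X$ of dimension $d$ by
$$w_\tau(X)=\tau^d\Lambda^{-d(d-1)/2}\deg X.$$

**Proposition 3.6.** *There are constants $c_2,C_2>0$ with the following property. Let $\Sigma$ be a finite set, and suppose that*
$$\Lambda\ge C_2\log3\tau,\qquad\hat h\le c_2\Lambda/\tau\ \text{ on }\Sigma.\tag{3.4}$$

1. *Any finite covering of $\Sigma$ by subvarieties can be replaced by a covering by translates of no greater total weight.*
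2. *If $|\Sigma\cap(x+B)|\le w_\tau(B)$ for every translate $x+B$, then $C_1\tau L-E_\Sigma$ is ample.*

*Proof.* (1) The possible total weights form a discrete set, so we may take a covering of minimal weight. Suppose that a member $X$ is not a translate, so that $0<d<g$. With $X'$ as in Lemma 2.1, minimality gives $w_\tau(X)\le w_\tau(X')$. Hence
$$\omega(X)\ll\frac{\deg X}{\deg X'}\le\tau\Lambda^{-d}\le\frac\tau\Lambda.$$
For $c_2$ small and $C_2$ large, Corollary 3.5 gives a section of degree less than $\tau\Lambda^{1-d}$ that vanishes on $\Sigma\cap X$ but not on $X$. The components of its zero set in $X$ have total weight less than $w_\tau(X)$. This contradicts minimality.

(2) Applying (1) to $\Sigma\cap X$ gives $|\Sigma\cap X|\le w_\tau(X)\le\tau^d\deg X$ for every $X$. Now use Lemma 2.2. ∎

## 4. Frobenius congruences and the determinant

### 4.1 Frobenius morphisms

We now assume in addition that all endomorphisms of $A$ are defined over $K$, and that they include the maximal order of a C.M. algebra of degree $2g$. We also assume that $K/\mathbb Q$ is Galois and contains the factors of this algebra. All torsion points are then defined over $K^{\rm ab}$.

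From now on $p$ denotes an odd prime that splits completely in $K$. For each such $p$ we fix a prime $\mathfrak p$ of $K$ above it. We use the following standard facts [ShT, ST].

The Frobenius at $\mathfrak p$ lifts to a central endomorphism $\pi=\pi_p$, with $\pi\bar\pi=p$ and $\hat h(\pi x)=p\,\hat h(x)$. Since $\pi$ and $\bar\pi$ are coprime, the reduction is ordinary. So inertia at $\mathfrak p$ acts on the divisible group $A[\pi^\infty]$ by the cyclotomic character. It acts trivially on the torsion of order prime to $p$. The same holds for quotients of $A$.

Let $I_p=\mathbb Z_p^\times$ be the inertia group of $\mathbb Q_p^{\rm ab}/\mathbb Q_p$. It maps onto the inertia group at $\mathfrak p$ in ${\rm Gal}(K^{\rm ab}/K)$, and this map does not depend on the place above $\mathfrak p$. Let $\Phi\in{\rm Gal}(K^{\rm ab}/K)$ be a Frobenius element at $\mathfrak p$.

### 4.2 Congruences

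**Definition 4.1.** Let $v$ be finite and $0<\epsilon<1$. A set $S'\subset A(\mathbb C_v)$ is *$\epsilon$-attached* to a finite set $S\subset A(\mathbb C_v)$ if the following holds. Whenever a section $s$ with $\|s\|_v\le1$ vanishes to order $m$ on $S$, its norm is at most $\epsilon^m$ on the closed polydisc of radius $\epsilon$ about each $y\in S'$.

In that case $|\partial^as(y)|_v\le\epsilon^{m-|a|}$. By convention, every set is $1$-attached to $S$.

**Lemma 4.1.** *Let $S$ be a finite set stable under ${\rm Gal}(\overline K/K^{\rm ab})$. Let $U$ be its stabiliser in $I_p$, and $e=[I_p:U]$. Let $v\mid\mathfrak p$.*

1. *If $e=1$, then $\Phi^{-1}\pi S$ is $p^{-1}$-attached to $S$.*
2. *For $\sigma\in I_p$, the set $\sigma S$ is $p^{-1/e}$-attached to $S$.*
3. *There is a subgroup $J\subset I_p$, independent of $v$, with $[J:J\cap U]\ge\min(e,p)$ and the following property. All the sets $\sigma\pi S$ with $\sigma\in J$ are $p^{-1}$-attached to a single set of at most $|S|$ points of $A(\mathbb C_v)$.*

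*Proof.* Let $\mathbb W$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. We first record a Schwarz lemma. Let $c\in\mathcal A(\mathbb W[[t]])$, and let $q$ be a monic separable polynomial over $\mathbb C_v$ with roots $t_i$ in the open unit disc.

> If $|t_0|<1$, $|q(t_0)|\le\epsilon$, and $y$ is within distance $\epsilon$ of $c(t_0)$, then $y$ is $\epsilon$-attached to $\{c(t_i)\}$.

Indeed, in a chart of the residue class, $(\partial^bs)\circ c$ is an integral power series divisible by $q^{m-|b|}$. So $|\partial^bs(c(t_0))|\le\epsilon^{m-|b|}$, and Taylor's formula gives the claim.

Let $\mathbb M$ be the extension of degree $e$ of $\mathbb W[1/p]$ fixed by $U$. Then $S$ is a union of Galois orbits over $\mathbb M$, which we treat separately.

Let $x\in S$, let $\varpi$ be a uniformiser of $\mathbb M(x)$, and let $f=\sum a_it^i$ be its minimal polynomial over $\mathbb M$. The ring of integers of $\mathbb M(x)$ is $\mathbb W[\varpi]$. By smoothness, $x=c(\varpi)$ for some $c\in\mathcal A(\mathbb W[[t]])$. The orbit of $x$ is the image under $c$ of the roots of $f$, and its conjugate by $\sigma\in I_p$ is the image of the roots of $f^\sigma$. Moreover
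$$\pi(c(t))\equiv c^\Phi(t^p)\pmod p.$$

(1) Use the curve $c^\Phi$ and $q=f^\Phi$, noting that $f^\Phi(t^p)\equiv f(t)^p$. This shows that $\pi S$ is attached to $\Phi S$. Apply the result to $\Phi^{-1}S$.

(2) Use $c$ and $q=f$, noting that $f^\sigma\equiv f$ modulo the maximal ideal of $\mathcal O_{\mathbb M}$.

(3) If $p\nmid e$, then $e\mid p-1$ and we take $J=I_p$. If $p^k\,\|\,e$ with $k\ge1$, take $J=1+p^k\mathbb Z_p$. In both cases
$$(\sigma a)^p\equiv a^p\pmod p\qquad(\sigma\in J,\ a\in\mathcal O_{\mathbb M}).$$
In the first case this holds because $e<p$. In the second, $\mathcal O_{\mathbb M}\subset\mathbb W[\zeta]$ with $\zeta$ of order $p^{k+1}$, and $J$ fixes $\zeta^p$.

Choose a monic separable $q\equiv\sum a_i^pt^i\pmod p$ of the same degree as $f$. Then $q(t^p)\equiv f^\sigma(t)^p$ for all $\sigma\in J$. Use the curve $c^\Phi$ and this $q$. ∎

### 4.3 The hypothesis (H) and the determinant

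Let $k\ge1$, and let $S_0,\dots,S_k\subset A(\overline K)$ be disjoint sets of $N$ points each. They satisfy **hypothesis (H)** for $\tau,\Lambda$ if their union satisfies (3.4) and
$$2k\,|S_i\cap(x+B)|\le w_\tau(B)$$
for every $i$ and every translate $x+B$ with $B\ne0$.

**Proposition 4.2.** *Assume (H).*

1. *Suppose that $S_i$ is $\epsilon_{i,v}$-attached to $S_0$ for $i\ge1$ and finite $v$, with $\epsilon_{i,v}=1$ for almost all $v$. Then*
$$\sum_{i\ge1}\sum_v\log\frac1{\epsilon_{i,v}}\ll k^{g/(g+1)}\Lambda.$$
2. *Suppose that at each $v\mid\mathfrak p$ all the $S_i$ are $p^{-1}$-attached to one set of at most $N$ points. If $k$ exceeds a suitable constant, then $k^{1/g}\log p\ll\Lambda$.*

*Proof.* Put $\theta=1+\lceil k^{1/(g+1)}\rceil$ in case 1, and $\theta=1$ in case 2. Proposition 3.6(2) applies to $\bigcup S_i$ with the parameter $\tau$. It also applies to $S_0$ with $\tau_0=\max(1,\tau k^{-1/g})$. Taking $B=A$ in (H) shows that $\tau_0\ll\tau k^{-1/g}$.

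Adding the resulting ample classes, we find a square $t\asymp\tau$ such that
$$tL-\theta E_{S_0}-\sum_{i\ge1}E_{S_i}$$
is ample. Let $T$ be a very large square. By Serre vanishing, the sections of degree $n=tT$ separate the jets of order less than $\theta T$ on $S_0$ and of order less than $T$ on the other $S_i$. By Lemma 2.3, the corresponding determinant $\Delta$ is nonzero on suitable small sections.

There are $R_0\asymp N(\theta T)^g$ rows from $S_0$ and $R_1\asymp kNT^g$ other rows. Note that $\theta R_0\ll R_1$.

At infinite places, (2.2) with $\varrho=t^{-1/2}$ gives $\log|\Delta|_v\le O(TR_1\log3\tau)$ for large $T$. The right side of (2.3) is $O(TR_1\Lambda)$, by (3.4). Hence
$$\sum_{v\nmid\infty}\log\frac1{|\Delta|_v}\ll TR_1\Lambda,\tag{4.1}$$
and every term on the left is nonnegative.

(1) At a finite place, a unimodular change of columns makes the last $R_1$ sections vanish to order $\theta T$ on $S_0$. The matrix is then block triangular. In its lower block, the $R_1/k$ rows from $S_i$ have entries of absolute value at most $\epsilon_{i,v}^{(\theta-1)T}$. So
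$$|\Delta|_v\le\prod_i\epsilon_{i,v}^{(\theta-1)TR_1/k},$$
and (4.1) gives the result.

(2) Choose an integer $m\asymp k^{1/g}T$ such that vanishing to order $m$ at $N$ points imposes at most $R_1/2$ conditions. For $k$ large we have $m\ge2T$. At $v\mid\mathfrak p$, a unimodular change makes at least $R_1/2$ columns have all entries of absolute value at most $p^{-(m-T)}$. These places have total weight $1/[K:\mathbb Q]$. So (4.1) gives $m\log p\ll T\Lambda$. ∎

## 5. Proof of the theorems

### 5.1 Reductions

Replacing $L$ by a power, or $K$ by a fixed finite extension, changes only the constants. Indeed, the obstruction index does not increase when $F$ grows, and taking conjugates back to $F$ multiplies degrees by a bounded factor.

Choose a finite set $\mathcal F$ containing one abelian variety $A'$ in each isogeny class of nonzero quotients of $A$, each with a line bundle $L'$. After extending $K$, we may assume the following:

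- $A$ satisfies the assumptions of Section 2;
- each $A'\in\mathcal F$ satisfies those of Sections 2 and 4;
- all homomorphisms between these varieties are defined over $K$, and hence so are all their abelian subvarieties.

It suffices to treat two cases.

- **(i)** $F/K$ is abelian and ramified above at most $\nu$ primes. Put $\kappa(r)=2r+1/r$.
- **(ii)** $F=K^{\rm ab}$. Put $\nu=0$ and $\kappa(r)=r^2+2r+1/r$.

In both cases put $\beta(r)=\kappa(r)-(r-1)/2$.

**Lemma 5.1.** *For every abelian subvariety $B\subsetneq A$ there are $A'\in\mathcal F$ and a homomorphism $\iota:A'\to A$ inducing an isogeny $\psi:A'\to A/B$, such that, uniformly in $B$:*

1. *$\hat h_{L'}(y)\ll\hat h(x)$ whenever $\iota y\in x+B$;*
2. *$\deg_{L'}\iota^{-1}(\widetilde B)\asymp\deg\widetilde B$ for every abelian subvariety $\widetilde B\supset B$.*

*Proof.* Let $L_B\le L$ be the quotient form of §3.1, which is a rational ample class on $A/B$. Take $A'$ isogenous to $A/B$. Composing an isogeny with the inverse square root of a symmetric endomorphism gives an isometry from $L'$ to $L_B$ in ${\rm Hom}(A',A/B)_{\mathbb R}$. Lift it to $\iota_0\in{\rm Hom}(A',A)_{\mathbb R}$.

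Let $\rho$ be the covering radius of the fixed lattice ${\rm Hom}(A',A)$ for the operator norm. Choose $\iota$ in this lattice within $\rho$ of $2\rho\iota_0$. Then
$$\rho^2L'\le\psi^*L_B\le9\rho^2L',$$
which gives (1).

By Fubini's theorem, $\deg\widetilde B\asymp\deg B\cdot\deg_{L_B}(\widetilde B/B)$. Also $\deg_{L'}\iota^{-1}(\widetilde B)\asymp\deg\psi\cdot\deg_{L_B}(\widetilde B/B)$. The case $\widetilde B=A$ shows that $\deg\psi\asymp\deg B$, and (2) follows. ∎

### 5.2 Orbits and good primes

An *orbit* is a set $S={\rm Gal}(\overline K/F)P+G$, where $G$ is a finite subgroup stable under ${\rm Gal}(\overline K/K)$. The height is constant on $S$.

Put $N=|S|$, and let $N_B$ be the cardinality of the image of $S$ in $A/B$. A translate of $B$ meets $S$ in $0$ or $N/N_B$ points. For $B$ of codimension $r\ge1$, put
$$u_S(B)=(\deg(S+B))^{1/r}=(N_B\deg B)^{1/r}.$$

In the rest of §5.2 and in §5.3, $A$ denotes a member of $\mathcal F$ and $g$ is its dimension. Call $p$ *good* if the following conditions hold:

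- $p\nmid N$;
- in case (i), $F/K$ is unramified above $p$;
- $\pi_p$ is injective on the image of $S$ in $A/B$, for every $B$.

**Lemma 5.2.** *At most $\nu+2\log_2N$ primes $p$ are not good. In case (ii), every $p\nmid N$ is good.*

*Proof.* Suppose that $p\nmid N$ and that injectivity fails for some $B$. Since $|G|$ divides $N$, it is prime to $p$, so $\pi$ acts on $G$ as Frobenius does. Let $Q$ be the image of $P$ in $A/(B+G)$, and let $F'$ be the field generated over $F$ by $P\bmod G$. Note that $[F':F]=N/|G|$.

The orbit $O$ of $Q$ under ${\rm Gal}(\overline K/F(\pi Q))$ lies in $Q+\ker\pi$. Its cardinality $m$ is greater than $1$ and divides $N$. Define
$$\xi_p=m^{-1}\sum_{Q'\in O}(Q-Q')\in\ker\pi.$$
For $\sigma$ in this Galois group, $\sigma\xi_p-\xi_p=\sigma Q-Q$. So $\xi_p$ is a torsion point defined over $F'$ but not over $F$. This is impossible in case (ii).

In case (i), consider such primes $p$ that are unramified in $F/K$. Inertia at $\mathfrak p$ moves $\xi_p$, while it fixes $F$ and every $\xi_{p'}$ with $p'\ne p$. So adjoining these points one at a time at least doubles the degree at each step. There are therefore at most $\log_2N$ of them. ∎

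If $p$ is good, every conjugate of $S$ or of $\pi_pS$ has $N$ points, and meets each translate of $B$ in at most $N/N_B$ points.

**Lemma 5.3.** *In case (ii), fix finitely many good primes. After translating $S$ by a torsion point, the sets $S$ and $\pi_pS$ have the same stabiliser in $I_p$ for each of them.*

*Proof.* Fix $p$. Translate $S$ by a point of $A[\pi^\infty]$ so that its stabiliser in $I_p$ has the least possible index. The stabiliser of $\pi S$ contains that of $S$. It is open in $\mathbb Z_p^\times$, so it has a topological generator $\sigma\ne1$.

The orbits $\sigma S$ and $S+\xi'$ meet for some $\xi'\in\ker\pi$, so they are equal. As $\sigma-1$ is surjective on $A[\pi^\infty]$, we can write $\xi'=\sigma\xi-\xi$. Then $\sigma$ stabilises $S-\xi$. By minimality the two stabilisers coincide.

This translation does not affect the stabilisers at the other primes, so we can treat the primes in turn. ∎

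### 5.3 Choice of the parameters

**Proposition 5.4.** *Let $S$ be an orbit of height $h>0$, and let $\Lambda$ exceed a large constant times $\log3N+\nu$. Suppose that*
$$u_S(B)\,\Lambda^{\beta(\operatorname{codim}B)}\gg N^{1/g}\Lambda^{\beta(g)}\quad\text{for all }B\subsetneq A.\tag{5.1}$$
*Then $h\gg N^{-1/g}\Lambda^{-\beta(g)}$.*

*Proof.* Let $a=g+1$. In case (ii) we also allow $a=(g+1)^2$. With a large constant $C_3$, put
$$\tau_a=C_3(\Lambda^aN)^{1/g}\Lambda^{(g-1)/2}.$$
We claim that
$$2\Lambda^aN/N_B\le w_{\tau_a}(B)\qquad(B\ne0).\tag{5.2}$$
If $B$ has dimension $b$ and codimension $r$, then
$$w_{\tau_a}(B)=C_3^b(\Lambda^aN)^{b/g}\Lambda^{br/2}\deg B.$$
This settles $B=A$. For $0<b<g$ we need $u_S(B)\gg(\Lambda^aN)^{1/g}\Lambda^{-b/2}$. By (5.1) it suffices that $\kappa(g)-\kappa(r)\ge a/g$. The worst case is $r=g-1$, where this reads
$$2-\frac1{g(g-1)}\ge1+\frac1g\quad\text{in case (i)},\qquad 2g+1-\frac1{g(g-1)}\ge g+2+\frac1g\quad\text{in case (ii)}.$$
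Both hold for $g\ge2$, which proves (5.2).

Put $p_0=\Lambda^{g+1}$ in case (i), and $p_0=\Lambda^{g^2+g+1}$ in case (ii). Then
$$p_0\tau_{g+1}/\Lambda=C_3N^{1/g}\Lambda^{\beta(g)}.$$
Suppose, for a contradiction, that $p_0h\le c_2\Lambda/\tau_{g+1}$. Since $\tau_{(g+1)^2}=\Lambda^{g+1}\tau_{g+1}$, we also have $h\le c_2\Lambda/\tau_{(g+1)^2}$. Moreover $\Lambda\ge C_2\log3\tau_a$, by the hypothesis on $\Lambda$.

By (5.2), hypothesis (H) therefore holds for the following families of $k+1$ disjoint sets:

- conjugates of $S$ and of the $\pi_pS$ with $p\le p_0$ good, when $k\le\Lambda^{g+1}$;
- in case (ii), conjugates of $S$, when $k\le\Lambda^{(g+1)^2}$.

Put $\ell=\log\Lambda$. By Chebotarev's theorem and Lemma 5.2, there are $\gg p_0/\ell$ good primes in $[p_0/2,p_0]$. In case (ii), apply Lemma 5.3 to them. This changes neither $h$ nor the $N_B$.

Let $e_p$ be the index of the stabiliser of $S$ in $I_p$. In case (i), every $e_p$ equals $1$. In case (ii), distinct conjugates of $S$, or of $\pi_pS$, are disjoint, because they are orbits. For $\Lambda$ large, one of three cases occurs.

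*First case: $k=\lceil\Lambda^{g+1}\ell^{-3/2}\rceil$ of the primes have $e_p=1$.* Take $S_0=S$ and the sets $\Phi_p^{-1}\pi_pS$. Their heights are $h$ and the numbers $ph$, so they are disjoint. Lemma 4.1(1) and Proposition 4.2(1) give $k\ell\ll k^{g/(g+1)}\Lambda$. Thus $k\ll(\Lambda/\ell)^{g+1}$, which is false for large $\Lambda$.

*Second case: some prime has $e_p>\Lambda^g$.* We are in case (ii), so also $p>\Lambda^g$. Put $k=\lfloor\Lambda^g\rfloor$. By Lemmas 4.1(3) and 5.3, there are $k+1$ distinct sets $\sigma\pi_pS$ with $\sigma\in J$. Proposition 4.2(2) gives $\Lambda\log p\ll\Lambda$, which is false.

*Third case: $l=\lceil p_0\ell^{-3/2}\rceil$ of the primes have $1<e_p\le\Lambda^g$.* Again we are in case (ii). Take $S_0=S$, and let $S_1,\dots,S_k$ be the other conjugates of $S$ under the groups $I_p$ for these primes. Then $k\le l\Lambda^g\le\Lambda^{(g+1)^2}$.

By Lemma 4.1(2), at each place above $\mathfrak p$ there are $e_p-1$ of these sets that are $p^{-1/e_p}$-attached to $S$. Proposition 4.2(1) gives
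$$l\ell\ll\sum_p\frac{e_p-1}{e_p}\log p\ll(l\Lambda^g)^{g/(g+1)}\Lambda.$$
Thus $l\ll p_0\ell^{-g-1}$, which is false. ∎

### 5.4 Conclusion

We return to the original variety $A$. Let $S$ be the set of $F$-conjugates of $P$. Put $\Lambda=C_4(\log3\delta+\nu)$ with $C_4$ large. Define
$$\Theta_0=\min_{B\subsetneq A}u_S(B)\,\Lambda^{\beta(\operatorname{codim}B)}.$$

*An upper bound for $\Theta_0$.* Put $\tau=2\delta\Lambda^{g-1}$. We may assume $\hat h(P)\le c_2\Lambda/\tau$, since otherwise the height bound already holds.

Let $V$ realise $\delta$. Its geometric components cover $S$, and their total weight is less than $w_\tau(A)$, because $\tau\Lambda^{-i}>\delta$ for $i\le g-1$. By Proposition 3.6, $S$ is covered by translates $x_j+B_j$ with $\sum w_\tau(B_j)<w_\tau(A)$.

Since $\sum1/N_{B_j}\ge1$, some $B=B_j$ satisfies $N_Bw_\tau(B)<w_\tau(A)$. Its codimension $r$ is then positive, and $u_S(B)\ll\delta\Lambda^{(r-1)/2}$. Hence
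$$\Theta_0\ll\delta\Lambda^{\kappa(r)}\le\delta\Lambda^{\kappa(g)}.\tag{5.3}$$

*Passing to a quotient.* Now let $B$, of codimension $r$, realise $\Theta_0$. Take $\iota:A'\to A$ as in Lemma 5.1, and put $S'=\iota^{-1}(S+B)$. This is an orbit in $A'$, with $G=\ker\psi$, of height $h'\ll\hat h(P)$.

For $B'\subsetneq A'$, the abelian subvariety $\widetilde B=B+\iota B'$ has the same codimension as $B'$, and $S'+B'=\iota^{-1}(S+\widetilde B)$. So $u_{S'}(B')\asymp u_S(\widetilde B)$. In particular $|S'|^{1/r}\asymp u_S(B)$.

The minimality of $B$ now gives (5.1) for $S'$. By (5.3), $\log3|S'|\ll\log3\delta+\log\Lambda$. So the condition on $\Lambda$ in Proposition 5.4 holds when $C_4$ is large.

If $h'>0$, Proposition 5.4 gives $\hat h(P)\gg1/\Theta_0$. If $h'=0$, then $P$ is torsion modulo $B$. In that case $P+B$ is a proper torsion coset, and the union $S+B$ of its conjugates satisfies $(\deg(S+B))^{1/r}\le\Theta_0$. With (5.3), this proves Theorems 1.1 and 1.2.

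For Theorem 1.3, take $F=K$ or $F=K^{\rm ab}$, and $\Lambda=C_4\log3|S|$. In place of (5.3) use the bound $\Theta_0\le|S|^{1/g}\Lambda^{\beta(g)}$, given by $B=0$. The rest of the argument is unchanged. ∎
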